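\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}[subsubsection]{Theorem}
\newtheorem{lemma}[subsubsection]{Lemma}
\newtheorem{proposition}[subsubsection]{Proposition}
\newtheorem{corollary}[subsubsection]{Corollary}

\newcommand{\FF}{{\mathbb F}}
\newcommand{\QQ}{{\mathbb Q}}
\newcommand{\CC}{{\mathbb C}}
\newcommand{\kb}{\bar{k}}
\newcommand{\sep}{\mathrm{sep}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\tpi}{\tilde{\pi}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\s}{\sigma}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Frob}{Frob}
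\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\reg}{reg}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\per}{per}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\Span}{Span}
\DeclareMathOperator{\trdeg}{tr.deg}

\begin{document}

\title[Zeta and $L$-values over varying function fields]{Mahler difference equations and algebraic independence of zeta and $L$-values over varying function fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Chang, Papanikolas and Yu determined the algebraic relations among the Carlitz zeta values of the fields $\FF_{p^r}(\theta)$, $r\geq 1$. We replace these fields by all global function fields inside $\overline{\FF_p(\theta)}$, and zeta functions by the Goss $L$-functions of all Artin representations, and we determine all algebraic relations among the values at positive integers. They come from multiplicativity in the representation, $p$-th powers, relations of Euler--Carlitz type, and monomial relations among periods. The monomial relations correspond exactly to linear relations among the indicator functions of the absolute Galois groups. We obtain the same description for partial zeta values of arbitrary conductor.
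\end{abstract}

\maketitle

\section{Introduction}

\subsection{Difference equations and transcendence}
Most algebraic independence results for special values in characteristic $p$ come from $t$-motives, through the criterion of Anderson, Brownawell and Papanikolas \cite{ABP} and the Galois theory of Papanikolas \cite{Pap}. That method starts from a fixed coefficient ring. Chang, Papanikolas and Yu \cite{CPY} showed that the constant field of this ring may vary, by passing to a common power of Frobenius. Our purpose is to let the whole function field vary. Two function fields in $\overline{\FF_p(\theta)}$ need not share a nonconstant element, so there may be no common variable $t$.

They do have a common finite extension, and this is enough for a second method, due to Denis \cite{Denis98,Denis06}, in which special values are realized as values of Mahler functions. It was developed by Pellarin \cite{Pel} and Estienne \cite{Est}, and Fernandes \cite{Fer} proved the general transcendence theorem that we use. We carry out this method on arbitrary curves and combine it with a determinant formula for $L$-values.

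\subsection{Goss zeta values and $L$-values}
Let $k=\FF_p(\theta)$, let $\CC_\infty$ be the completed algebraic closure of $\FF_p((1/\theta))$, and let $k^\sep\subseteq\kb\subseteq\CC_\infty$ be the separable and algebraic closures of $k$. By a \emph{base field} we mean a global function field $K\subseteq k^\sep$ over which $k^\sep$ is separable. The absolute value of $\CC_\infty$ induces a place $\infty$ of $K$. Every curve over a finite field of characteristic $p$, with any closed point as $\infty$, arises in this way. Any global function field in $\kb$ equals $K^{p^i}$ for a base field $K$ and an integer $i$, so the separability condition loses nothing.

Let $A\subseteq K$ be the ring of functions regular away from $\infty$, and let $\FF_\infty\subseteq K_\infty$ be the residue field at $\infty$, of cardinality $q_\infty$. For each $K$ fix a sign function $\sgn:K_\infty^\times\to\FF_\infty^\times$ and a homomorphism $I\mapsto[I]$ from the fractional ideals of $A$ to $\kb^\times$ with $[bA]=b/\sgn(b)$, for instance Goss's exponentiation of ideals \cite[Ch.~8]{Goss}. Put $G_K=\Gal(k^\sep/K)$. An \emph{Artin representation} is a homomorphism $\rho:G_K\to\GL(V)$ with open kernel, where $V$ is a finite-dimensional $\kb$-vector space. For $n\geq1$ put
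\[
L_K(\rho,n):=\prod_{\fp}\det\bigl(1-[\fp]^{-n}\rho(\Frob_\fp)\mid V^{I_\fp}\bigr)^{-1},
\qquad
\zeta_K(n):=\sum_{I\subseteq A}[I]^{-n}.
\]
Here $\fp$ runs over the primes of $A$, $\Frob_\fp$ is an arithmetic Frobenius and $I_\fp$ is its inertia group. Let $\tpi_K$ be such that $\tpi_KA$ is the lattice of a rank one Drinfeld $A$-module over $\kb$. We write $x\sim y$ if $x/y\in\kb^\times$.

Two kinds of relations are evident. Up to $\sim$, the value $L_K(\rho,n)$ is the product of the values of the composition factors of $\rho$. Also $L_K(\rho,n)^p=L_K(\rho^{(p)},pn)$, where $\rho^{(p)}$ is obtained by raising matrix entries to the $p$-th power. So it suffices to study irreducible $\rho$ and $p\nmid n$.

To define parity, let $D_K\subseteq G_K$ be the group of elements preserving the absolute value. Choose a uniformizer $\varpi\in K$ at $\infty$ with $\sgn(\varpi)=1$, and $\eta\in k^\sep$ with $\eta^{q_\infty-1}=-1/\varpi$. Then $\eps(g):=g(\eta)/\eta$ is a character of $D_K$ of order $q_\infty-1$. We call $(\rho,n)$ \textbf{even} if $D_K$ acts on $V$ by the scalars $\eps^n$, and \textbf{odd} otherwise.

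The evaluation of even zeta values goes back to Carlitz \cite{Carlitz}, and Goss treated general $A$ in the abelian case \cite[Ch.~8]{Goss}. For $K=\FF_q(\theta)$, Yu \cite{Yu} proved the transcendence of all zeta values using the formulas of Anderson and Thakur \cite{AT}, and Chang and Yu \cite{CY} found all their algebraic relations. The main theorem of \cite{CPY} treats the fields $\FF_{p^r}(\theta)$ simultaneously. Matsuzuki \cite{Mat} extended it to multiple zeta values, a direction that we do not pursue. Green and Ngo Dac \cite{GND} treated the zeta values of a single elliptic curve. Lutes and Papanikolas \cite{LP} found the transcendence degree of the Dirichlet $L$-values at $n=1$ for a prime modulus, when $A$ has class number one. Recently Ye \cite{Ye}, building on work of Gezmi\c{s} and Namoijam \cite{GN}, proved that each $L_K(\rho,n)$ is transcendental for $K=\FF_q(\theta)$.

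Our main theorem has no restriction on the genus, the place $\infty$, the representation, or the relative position of the fields. Let $\one_K:\Aut(k^\sep)\to\QQ$ be the indicator function of $G_K$.

\begin{theorem}\label{main}
Let $K$ run through all base fields.
\begin{enumerate}
\item[(a)] If $(\rho,n)$ is even, then $L_K(\rho,n)\sim\tpi_K^{\,n\dim\rho}$.
\item[(b)] Let $S$ be a finite set of base fields. A monomial $\prod_{K\in S}\tpi_K^{m_K}$, with $m_K\in\mathbb Z$, lies in $\kb$ if and only if $\sum_{K\in S} m_K\one_K=0$. Moreover
\[
\trdeg_{\kb}\kb(\tpi_K:K\in S)=\dim_\QQ\Span\{\one_K:K\in S\}.
\]
\item[(c)] The values $L_K(\rho,n)$, for all $K$, all isomorphism classes of irreducible $\rho$, and all $n$ prime to $p$ with $(\rho,n)$ odd, are algebraically independent over the field generated over $\kb$ by all the $\tpi_K$.
\end{enumerate}
\end{theorem}

For zeta values this reads as follows.

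\begin{corollary}\label{zeta}
For distinct base fields $K_1,\dots,K_d$, let $q_i$ be the cardinality of the residue field of $K_i$ at $\infty$. For $s\geq 1$, the transcendence degree over $\kb$ of $\kb\bigl(\bigcup_{i=1}^d\{\tpi_{K_i},\zeta_{K_i}(1),\dots,\zeta_{K_i}(s)\}\bigr)$ is
\[
\dim_\QQ\Span\{\one_{K_1},\dots,\one_{K_d}\}
+\sum_{i=1}^d\biggl(s-\Bigl\lfloor\frac sp\Bigr\rfloor-\Bigl\lfloor\frac s{q_i-1}\Bigr\rfloor+\Bigl\lfloor\frac s{p(q_i-1)}\Bigr\rfloor\biggr).
\]
\end{corollary}

For $K_r=\FF_{p^r}(\theta)$ the first term is $d$, and we recover the main theorem of \cite{CPY}. In general it can be smaller. If $K_4/K_0$ is biquadratic with intermediate fields $K_1,K_2,K_3$, then (b) gives $\tpi_{K_1}\tpi_{K_2}\tpi_{K_3}\sim\tpi_{K_0}\tpi_{K_4}^2$.

In characteristic $p$, characters do not span the functions on a group of order divisible by $p$. Partial zeta values therefore need a separate statement. Let $G$ be a finite abelian quotient of $G_K$, and let $\Sigma$ be a finite set of primes of $A$ containing the ramified ones. For $v:G\to\kb$ put
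\[
Z_K(v,n):=\sum_{I\subseteq A,\ (I,\Sigma)=1}v(\Frob_I)\,[I]^{-n}.
\]
Call $v$ \textbf{even} (for $n$) if $v(gx)=\eps(g)^nv(x)$ for all $g\in D_K$ and $x\in G$.

\begin{theorem}\label{partial}
If $v$ is even, then $Z_K(v,n)\in\kb\,\tpi_K^n$. Suppose that for each pair $(K,n)$ with $p\nmid n$ we choose $G$, $\Sigma$ and a family of functions $v$ that is linearly independent modulo the even functions. Then Theorem \ref{main}(c) remains true when the values of the one-dimensional $\rho$ are replaced by these $Z_K(v,n)$.
\end{theorem}

For example, let $A=\FF_q[\theta]$, let $\mathfrak f\in A$ be nonconstant, and let $G=(A/\mathfrak f)^\times$. For any $n\geq 1$, the Hurwitz zeta values $\sum a^{-n}$, summed over the monic $a$ in each class of $G$, generate a field of transcendence degree $1+|G|(q-2)/(q-1)$. For $n=1$ and $\mathfrak f$ prime this is the formula of \cite{LP}.

\subsection{Outline}
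In \S2 we transfer the theorem of Fernandes to curves and prove a criterion for the algebraic independence of Mahler functions. In \S3 we express certain Euler products as finite determinants. In \S4 we attach a difference equation to each triple $(K,\rho,n)$ and find that $L_K(\rho,n)$ is a determinant of size $\dim\rho$. Some of its columns are algebraic multiples of $\tpi_K^n$. We show that the entries of all remaining columns are algebraically independent, and the theorems follow.

\section{Mahler functions on curves}

\subsection{Notation}
\subsubsection{Table of symbols.} For a base field $K$ we use the following symbols.
\\$\FF_q:=$ the constant field of $K$.
\\$\delta:=$ the degree of $\infty$, so that $q_\infty=q^\delta$.
\\$\cK:=$ the fraction field of $K\otimes_{\FF_q}\kb$. We view $b\in K$ as the function $b\otimes1$.
\\$X_K:=$ the smooth projective curve over $\kb$ with function field $\cK$.
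\\$\xi=\xi_K:=$ the point of $X_K$ given by the inclusion $K\subseteq\kb$, so that $b(\xi)=b$.
\\$\cK_\infty:=$ the product of the completions of $\cK$ at the $\delta$ points above $\infty$.
\\$\cK^\sep:=k^\sep\otimes_K\cK$ and $\cK_\infty^\sep:=k^\sep\otimes_K\cK_\infty$.
\\$\phi:=$ the $\kb$-linear endomorphism of $\cK$ given by $b\otimes c\mapsto b^q\otimes c$.

\subsubsection{Twisting}
Write $P\mapsto P^{(i)}$, $i\in\mathbb Z$, for the iterates of the $q$-Frobenius on points of $X_K$. Then $(\phi f)(P)=f(P^{(1)})$, and $\dv\phi f=\phi^*\dv f$, where $\phi^*P=qP^{(-1)}$. The \emph{periodic} points are those defined over $\overline{\FF}_p$, and they lie above the places of $K$. The other points are the $\FF_q$-embeddings $K\to\kb$. The absolute value gives a reduction map $P\mapsto\bar P$ onto the periodic points, and $\bar\xi$ lies above $\infty$.

We extend $\phi$ to $\cK_\infty$ by continuity, and to $\cK^\sep$ and $\cK_\infty^\sep$ by the $q$-th power map on $k^\sep$. It commutes with $G_K$.

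\subsubsection{Frames}\label{frames}
A \emph{frame} is a base field $E$ whose place $\infty$ has degree one, together with a uniformizer $z\in E$ at that place. Every finite subset of $k^\sep$ lies in a frame. Let $\FF_Q$ be the constant field of $E$ and $\cE$ the function field of $X_E$. Expansion at $\bar\xi_E$ embeds $\cE$ in $\kb((z))$, and the Frobenius of $\cE$ becomes
\[
\s:x(z)\mapsto x(z^Q).
\]
We use two simple facts about $x\in\kb((z))$. If $\s x\in\kb x$, then $x\in\kb$, by comparing orders. If $x^p\in\cE$, then $x\in\cE$, because $z$ is a separating element of $\cE$.

Put $\alpha_j:=z(\xi_E)^{Q^j}$, so that $\alpha_j\to0$. Call a series \emph{admissible} if it converges in a punctured disc about $0$ and its coefficients lie in a finite extension of $k$. Every $x\in\cE$ is admissible, and $x(\alpha_j)=x(\xi_E^{(j)})\in\kb$ for $j\gg0$.

Suppose that $K\subseteq E$, and write $Q=q^\ell$, so that $\delta\mid\ell$. Then $E\otimes_K\cK$ is a product of $\ell$ fields permuted cyclically by $\phi$. One of them is $\cE$, and on it $\phi^\ell=\s$. Let
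\[
\iota:E\otimes_K\cK_\infty\to\kb((z))
\]
be the projection to the completion of $\cE$ at $\bar\xi_E$. It satisfies $\iota\phi^\ell=\s\iota$.

\subsection{Values of Mahler functions}
Fix a frame for the rest of \S2.

\begin{theorem}[Fernandes {\cite[Th\'eor\`eme 1.1]{Fer}}]\label{Fer}
Let $w$ be a column of admissible power series with $w(z^Q)=B(z)w(z)$, where $B$ is an invertible matrix over $\kb(z)$. Let $\alpha\in\kb$, $0<|\alpha|<1$, lie in the disc of convergence. If no $\alpha^{Q^i}$, $i\geq0$, is a pole of $B$ or $B^{-1}$, then $\trdeg_{\kb}\kb(w(\alpha))=\trdeg_{\kb(z)}\kb(z)(w)$.
\end{theorem}

\begin{corollary}\label{values}
Let $x_1,\dots,x_e$ be admissible series with $\s x_i\in\cE^\times x_i+\cE$. Then for $j\gg0$,
\[
\trdeg_{\kb}\kb(x_1(\alpha_j),\dots,x_e(\alpha_j))=\trdeg_\cE\cE(x_1,\dots,x_e).
\]
\end{corollary}

\begin{proof}
The space $W=\cE+\sum\cE x_i$ is $\s$-stable and finite-dimensional over $\kb(z)$. Since $z$ is separating, $\s\cE$ spans $\cE$ over $\kb(z)$, and hence $\s W$ spans $W$. So a $\kb(z)$-basis $w$ of $W$ consisting of power series satisfies a system as in Theorem \ref{Fer}. For $j\gg0$ that theorem applies at $\alpha_j$, and $w(\alpha_j)$ generates the same field over $\kb$ as the $x_i(\alpha_j)$.
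\end{proof}

\subsection{An independence criterion}
The next result is a characteristic $p$ version of a criterion of Kubota \cite{Kub}; compare \cite{Denis06,Pel}. Separating unipotent coordinates by the characters of a torus is also the idea of \cite[\S3]{CPY}.

\begin{proposition}\label{criterion}
Let $\omega_1,\dots,\omega_d\in\kb((z))^\times$ satisfy $\s\omega_i/\omega_i\in\cE$. Let $\Lambda$ be the group that they generate in $\kb((z))^\times/\cE^\times$, and put $\cE_1=\cE(\omega_1,\dots,\omega_d)$.
\begin{enumerate}
\item[(a)] We have $\trdeg_\cE\cE_1=\rank\Lambda$.
\item[(b)] Let $\mu_1,\dots,\mu_e$ be monomials in the $\omega_i$ such that the classes in $\Lambda$ of the $\mu_i^{p^c}$, for $1\leq i\leq e$ and $c\geq0$, are pairwise distinct. For each $i$ let $\mathbf x_i$ be a finite tuple of series $x$ with $\s x\in(\s\mu_i/\mu_i)x+\cE$, linearly independent over $\kb$ modulo $\cE+\kb\mu_i$. Then the entries of $\mathbf x_1,\dots,\mathbf x_e$ are algebraically independent over $\cE_1$.
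\end{enumerate}
\end{proposition}

\begin{proof}
(a) Representatives of distinct classes in $\Lambda$ are linearly independent over $\cE$. Indeed, write a shortest relation as $\sum w_i=0$, absorbing the coefficients. Applying $\s$ shows that all $\s w_i/w_i$ are equal, so the ratios $w_i/w_1$ are constant, which is absurd. Thus $\cO=\cE[\omega_1^{\pm1},\dots,\omega_d^{\pm1}]$ is graded by $\Lambda$ with one-dimensional pieces. This gives (a).

(b) By \S\ref{frames}, $\Lambda$ has no $p$-torsion, so $\mathrm T=\Hom(\Lambda,\kb^\times)$ separates its elements. The group $\mathrm T$ acts on $\cO$ and $\cE_1$, commuting with $\s$. An eigenvector of $\mathrm T$ in $\cE_1$ is a homogeneous element of $\cO$, because its ideal of denominators is graded and so contains a unit.

Put $\mathbf y_i=\mathbf x_i/\mu_i$. Then $\s\mathbf y_i=\mathbf y_i+\mathbf b_i$, where $\mathbf b_i$ has entries in $\cE\mu_i^{-1}$. Suppose that $P(\mathbf y)=0$ with $0\neq P\in\cE_1[Y]$. Take $P$ monic with least leading monomial in the degree-lexicographic order, and let $P^\s$ be the result of applying $\s$ to its coefficients. Minimality gives $P^\s(Y+\mathbf b)=P(Y)$. Each Hasse derivative $P'$ of $P$ of positive order satisfies the same identity. Hence $P'(\mathbf y)$ is $\s$-invariant and lies in $\kb$, and by minimality $P'$ equals this constant. Therefore $P_0=P-P(0)$ is an additive polynomial over $\kb$, say
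\[
P_0=\sum_{i,c}\lambda_{i,c}(Y_i)^{p^c},
\]
with linear forms $\lambda_{i,c}$ over $\kb$, not all zero.

The element $y=P_0(\mathbf y)$ lies in $\cE_1$, and $\s y-y=\sum\lambda_{i,c}(\mathbf b_i)^{p^c}$. The terms are homogeneous of distinct degrees. Fix $(i,c)$ with $\lambda=\lambda_{i,c}\neq0$, and let $\chi\neq1$ be the character by which $\mathrm T$ acts on $\mu_i^{-p^c}$. A suitable $\kb$-linear combination $y'$ of the $\mathrm T$-translates of $y$ satisfies $\s y'-y'=\lambda(\mathbf b_i)^{p^c}$. Then $\gamma y'-\chi(\gamma)y'\in\kb$ for all $\gamma\in\mathrm T$.

Choose $\gamma_0$ with $\chi(\gamma_0)\neq1$. The element $y''=(\gamma_0y'-y')/(\chi(\gamma_0)-1)$ differs from $y'$ by a constant and satisfies $\gamma y''=\chi(\gamma)y''$. So $y''\in\cE\mu_i^{-p^c}$. Now $\lambda(\mathbf y_i)^{p^c}-y''$ is $\s$-invariant, say equal to $\kappa^{p^c}$ with $\kappa\in\kb$. Hence $(\lambda(\mathbf x_i)-\kappa\mu_i)^{p^c}\in\cE$. By \S\ref{frames} we get $\lambda(\mathbf x_i)\in\cE+\kb\mu_i$, a contradiction.
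\end{proof}

\section{A determinant formula}

\subsection{The trace formula}\label{setting}
Let $R$ be a finite-dimensional commutative $\kb$-algebra. A subscript $\CC$ denotes extension of scalars from $\kb$ to $\CC_\infty$. Finitely generated projective modules of constant rank over $R$ or $R[t]$ are free.

Fix $\vartheta\in\kb$ with $|\vartheta|>1$. Let $M=R[t]^e$ and $M_\infty=R((1/t))^e$. Let $M'$ be an $R[t]$-module with $M\subseteq M'\subseteq(t-\vartheta)^{-n}M$ and $M'/M$ free over $R$. Consider an operator
\[
\psi f=\Phi(t)f(t^q)\qquad\text{with}\qquad\psi M\subseteq M',
\]
where $\Phi$ is a square matrix. Put
\[
L(T):=\prod_{\wp}{\det}_R(1-T\psi\mid M/\wp M)^{-1}\in R[[T]],
\]
where $\wp$ runs over the monic irreducible polynomials in $\FF_q[t]$. This makes sense because $t-\vartheta$ is a unit modulo $\wp$.

Write $\Phi=\sum_{i\geq0}\Phi_it^i$, so that $|\Phi_i|=O(|\vartheta|^{-i})$, and put $\Phi_i=0$ for $i<0$. Fix $r\in|\CC_\infty^\times|$ with $|\vartheta|<r<|\vartheta|^q$. Let $\cQ$ be the Banach $R_\CC$-module of series $\sum_{j\geq1}v_jt^{-j}$, $v_j\in R_\CC^e$, that converge on $|t|\geq r$. Let $\psi^\flat$ be the operator on $\cQ$ with block matrix $(\Phi_{qj-l})_{l,j\geq1}$. In the rescaled orthonormal basis its entries are
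\begin{equation}\label{decay}
O\bigl((r/|\vartheta|^q)^j\,(|\vartheta|/r)^l\bigr).
\end{equation}
So $\psi^\flat$ has a Fredholm determinant, which is entire in $T$ (see \cite{Serre}, and \cite[Part A]{Col} for coefficients in a Banach algebra).

The following is Dwork's trace formula \cite{Dwork} modulo $p$, as used in \cite{TW,And}. We recall the argument.

\begin{lemma}\label{trace}
We have $L(T)=\det(1-T\psi^\flat\mid\cQ)$.
\end{lemma}

\begin{proof}
Replace $\Phi$ by its polynomial truncations. Both sides converge coefficientwise, the right side by \eqref{decay}. So we may assume that $\Phi$ is a polynomial.

Let its coefficients first be indeterminates over the Witt ring of $\overline{\FF}_p$. Put $B=(\Phi_{qj-l})_{l,j\geq0}$ and $\Phi_{(d)}(t)=\Phi(t)\Phi(t^q)\cdots\Phi(t^{q^{d-1}})$. The $j$-th diagonal block of $B^d$ is the coefficient of $t^{(q^d-1)j}$ in $\Phi_{(d)}$. Hence $(q^d-1)\tr B^d=\sum_{x^{q^d-1}=1}\tr\Phi_{(d)}(x)$, and so
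\[
\prod_x\det\bigl(1-T^{d(x)}\Phi_{(d(x))}(x)\bigr)^{-1}=\frac{\det(1-TB)}{\det(1-qTB)}.
\]
Here $x$ runs over the orbits of $x\mapsto x^q$ on the roots of unity of order prime to $p$, and $d(x)$ is the length of the orbit. Reduce modulo $p$ and specialize. The left side becomes $L(T)\det(1-T\Phi_0)$, and the right side becomes $\det(1-T\Phi_0)\det(1-T\psi^\flat)$.
\end{proof}

\subsection{The regulator}
For $f\in M_\infty$ let $f^-$ be the sum of its terms of negative degree. Write $M'=M\oplus\Pi$, where $\Pi$ consists of the elements vanishing at $t=\infty$. If $f$ is holomorphic at $\vartheta^q$, then the principal part $\beta(f)$ of $\psi f$ at $\vartheta$ lies in $\Pi_\CC$. Define
\[
U:=\{f\in M_\infty:(1-\psi)f\in M'\},\qquad\reg(f):=((1-\psi)f)^-+\beta(f).
\]
Thus $\reg(f)$ is the principal part at $\vartheta$ of the meromorphic continuation $(1-\psi)f+\psi f$ of $f$. It vanishes on $M\subseteq U$.

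The next theorem is modelled on Taelman's class formula \cite{Tae} and its extensions \cite{Dem,ANT,CGL}. We need a form with coefficients in $\kb$, which we prove directly.

\begin{theorem}\label{class}
Suppose that $L(1)\in R_\CC^\times$. Then every $f\in U$ converges for $r\leq|t|<\infty$, and its coefficients are defined over a finite extension of $k$. The $R$-module $U/M$ is free of the same rank as $\Pi$, and for any bases,
\[
L(1)\in R^\times\cdot\det(\reg:U/M\to\Pi_\CC).
\]
\end{theorem}

\begin{proof}
Put $\psi^-v=(\psi v)^-$, and note that $\Pi_\CC\subseteq\cQ$. For a monomial $v\in\cQ$, the series $\psi^\flat v$ is the principal part at $0$ of the rational function $\psi v$. Partial fractions give $\psi^-=\psi^\flat+\beta$ on $\cQ$. The matrix entries of $\beta$, and hence of $\psi^-$, tend to zero. By Lemma \ref{trace}, $L(1)$ is the Fredholm determinant of
\[
\mathbf B:\cQ\oplus\Pi_\CC\to\cQ\oplus\Pi_\CC,\qquad(v,w)\mapsto\bigl((1-\psi^-)v-w,\ \beta(v)+w\bigr).
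\]

Write $\cQ=W_\CC\oplus t^{-N}\cQ$, where $W=\bigoplus_{j=1}^NR^et^{-j}$. For large $N$, the operator $\psi^-$ strictly raises the order of vanishing on $t^{-N}\cQ$ and has norm less than $1$ there. So $1-\psi^-$ is invertible on $t^{-N}\cQ$, with determinant $1$. Hence $L(1)$ is the determinant of the Schur complement $\mathbf S$ on $(W\oplus\Pi)_\CC$. Explicitly, $\mathbf S(v_0,w)=\mathbf B(v_0+v_1,w)$, where $v_1\in t^{-N}\cQ$ is the unique element for which the $t^{-N}\cQ$-component of the right side vanishes.

The $W$-component of $\mathbf S$ is
\[
\mathbf S_1(v_0,w)=(1-\psi^-)v_0-w\bmod t^{-N}\cQ.
\]
This map is defined over $R$, and it is surjective because $\mathbf S$ is invertible. So its kernel in $W\oplus\Pi$ is free of the same rank as $\Pi$. Up to $R^\times$, the determinant of $\mathbf S$ is that of its $\Pi$-component on this kernel.

Finally, $U/M$ is the module of formal series $v=v^-$ with $(1-\psi^-)v\in\Pi$. Given $(v_0,w)\in\ker\mathbf S_1$, the equation $(1-\psi^-)v=w$ determines the remaining coefficients of $v$ by a linear recursion defined over a finite extension of $k$. Its unique solution is the convergent series $v_0+v_1$. So $\ker\mathbf S_1\cong U/M$, and the $\Pi$-component of $\mathbf S$ becomes $\reg$.
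\end{proof}

\section{Application to zeta and $L$-values}

\subsection{Rank one theory}\label{rankone}
Fix a base field $K$. The function $a$ below is Drinfeld's shtuka function (see \cite{Tha}) with Frobenius acting on the curve instead of the constants. For $K=\FF_q(\theta)$ it is $\theta-t$, where $t=\theta\otimes1$.

For $a\in\cK^\times$ put $a_i:=a\,\phi(a)\cdots\phi^{i-1}(a)$. If $a$ is a unit above the prime $\fp$, put $\lambda(\fp):=\prod_{P\mid\fp}a(P)$, and extend $\lambda$ multiplicatively.

\begin{lemma}\label{shtuka}
There are $a\in\cK^\times$ and a divisor $\Xi$ of degree zero, containing no periodic point, such that
\[
\dv a=\xi-\bar\xi+\phi^*\Xi-\Xi,\qquad(\varpi a_\delta)(\bar\xi)=-1,
\]
and $\lambda(bA)=b/\sgn(b)$ for all $b\in K^\times$.
\end{lemma}

\begin{proof}
On $\Pic^0(X_K)$ the map $\phi^*-1$ is dual to Lang's isogeny, so it is surjective with finite kernel. This gives $a$ and $\Xi$ with the stated divisor, and $\Xi$ may be moved in its class. That class is a difference of fibre classes of two nonconstant maps $X_K\to\mathbb P^1$, defined over a finite extension $k'$ of $k$. These maps send periodic points into $\mathbb P^1(k'\overline{\FF}_p)$, and we take fibres over a point outside this set. We then scale $a$ so that $(\varpi a_\delta)(\bar\xi)=-1$.

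Apply Weil reciprocity to $a$ and $b$. The tame symbols above the primes of $A$ have product $\lambda(bA)$. Those at the nonperiodic points have product $b^{-1}$, since $b(P^{(-1)})^q=b(P)$ gives $b(\phi^*\Xi-\Xi)=1$. Those above $\infty$ have product $(-(\varpi a_\delta)(\bar\xi))^{\ord_\infty b}\sgn(b)=\sgn(b)$. The product of all the symbols is $1$.
\end{proof}

It follows that $\chi_0(I)=[I]/\lambda(I)$ is a character of $\Pic A$. By class field theory it is an unramified character of $G_K$ that is trivial on $D_K$. Replacing $[\,\cdot\,]$ by $\lambda$ amounts to multiplying $\rho$ by $\chi_0^{-n}$, and likewise $v$ after enlarging $G$. This preserves parity and the hypotheses of both theorems. \emph{From now on we assume that $[I]=\lambda(I)$.}

In the completion $\kb((\varpi))$ at $\bar\xi$, the series $-\varpi a_\delta$ has constant term $1$. Put
\[
\omega_K:=\eta\otimes\prod_{i\geq0}\phi^{\delta i}(-\varpi a_\delta)^{-1}\in k^\sep\otimes_K\kb((\varpi)).
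\]
Then $\phi^\delta\omega_K=a_\delta\omega_K$. In a frame containing $K(\eta)$ we also write $\omega_K$ for $\iota(\omega_K)$. This is an admissible series, and
\begin{equation}\label{omega}
\s\omega_K=a_\ell\,\omega_K.
\end{equation}

\subsection{Relations among the special functions}
Reading period relations from divisors is familiar from \cite{ABP,BCPW}. Here the divisors live on the curve of a common frame.

\begin{lemma}\label{monomial}
Let $S$ be a finite set of base fields, and let $E$ be a frame containing each of them and its element $\eta$. Let $m_K\in\mathbb Z$. Some positive power of $\prod_{K\in S}\omega_K^{m_K}$ lies in $\cE$ if and only if $\sum m_K\one_K=0$.
\end{lemma}

\begin{proof}
Let $\Delta_K$ and $\Xi_K$ be the pullbacks to $X_E$ of $\sum_{0\leq i<\ell}q^i\xi_K^{(-i)}$ and $\Xi$. Reduction commutes with finite flat pullback, so \eqref{omega} gives
\begin{equation}\label{divomega}
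\dv(\s\omega_K/\omega_K)=\Delta_K-\bar\Delta_K+(\s^*-1)\Xi_K.
\end{equation}

Let $\gamma$ be the restriction to $E$ of an automorphism of $k^\sep$. Let $p^{i(\gamma)}$ be the power with $1\leq p^{i(\gamma)}<Q$ by which $\gamma$ acts on $\FF_Q$. Then $P_\gamma:b\mapsto\gamma(b)^{1/p^{i(\gamma)}}$ is an $\FF_Q$-embedding, hence a nonperiodic point of $X_E$. The map $X_E\to X_K$ is unramified at nonperiodic points. For $0\le i<\ell$, the points above $\xi_K^{(-i)}$ are the $P_\gamma$ with $\gamma|_K=\mathrm{id}$ and $p^{i(\gamma)}=q^i$. Since $\one_K$ depends only on the restriction to $E$, we can write
\[
\Delta_K=\sum_\gamma\one_K(\gamma)\,p^{i(\gamma)}P_\gamma.
\]
Distinct $\gamma$ give points in distinct Frobenius orbits. Otherwise one $\gamma$ would be the $p^c$-th power of another with $c>0$, whereas $\gamma(z)$ is never a $p$-th power in $k^\sep$.

On an infinite orbit, a nonzero divisor in the image of $\s^*-1$ involves at least two points. If a positive power of $\prod\omega_K^{m_K}$ lies in $\cE$, then \eqref{divomega} therefore forces $\sum m_K\Delta_K=0$, that is, $\sum m_K\one_K=0$.

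Conversely, suppose that $\sum m_K\Delta_K=0$. Then also $\sum m_K\bar\Delta_K=0$. So $x=\prod\omega_K^{m_K}$ satisfies $\dv(\s x/x)=(\s^*-1)\Xi'$, with $\Xi'=\sum m_K\Xi_K$. The kernel of $\s^*-1$ on $\Pic^0(X_E)$ is finite, so $c\,\Xi'=\dv y$ for some $c\geq1$ and $y\in\cE^\times$. Then $\s(x^c/y)\in\kb\,x^c/y$, and hence $x^c\in\kb y\subseteq\cE$.
\end{proof}

For $n\geq1$ define the operator $\psi:=a^{-n}\phi$ on $\cK^\sep$ and $\cK^\sep_\infty$.

\begin{corollary}\label{injective}
The operator $1-\psi$ is injective on $\cK^\sep$.
\end{corollary}

\begin{proof}
A nonzero fixed element lies in $E\otimes_K\cK$ for a large frame $E$. Since the factors are permuted cyclically, its component $y\in\cE$ is nonzero, and $\s y=a_\ell^ny$. Then $\omega_K^n\in\kb y$, contrary to Lemma \ref{monomial}.
\end{proof}

\subsection{Formulas for $L$-values}\label{formulas}
Fix $K$ and $n\geq1$. We treat two cases together.
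\begin{enumerate}
\item[(I)] $R=\kb$, and $(\rho,V)$ is an Artin representation of dimension $m$.
\item[(II)] $R=\kb[G]$ for a finite abelian quotient $G$ of $G_K$, and $m=1$. Here $V$ is the space of functions on $G$, with $(\rho(g)v)(x)=v(gx)$.
\end{enumerate}
In both cases $V$ and its $\kb$-dual $V^*$ are free of rank $m$ over $R$, which acts on $V^*$ by transposition. In case (II) we identify $V^*$ with $R$. Let $\Sigma$ be a finite set of primes containing the ramified ones, and put
\[
\Theta:=\prod_{\fp\notin\Sigma}{\det}_R\bigl(1-[\fp]^{-n}\rho(\Frob_\fp)\bigr)^{-1}\in R_\CC^\times.
\]
In case (I) we have $\Theta\sim L_K(\rho,n)$. In case (II) we have $\langle\Theta,v\rangle=Z_K(v,n)$.

\subsubsection{The lattice}
Let $K'/K$ be the extension cut out by $\rho$. By Galois descent,
\[
\cM:=\Hom_{G_K}(V,\cK^\sep)
\]
is free of rank $m$ over $R\otimes\cK$. The operator $\psi$ acts on it through the target. For a point $P\nmid\infty$ of $X_K$, let $\cO_P$ be its local ring and $w_P$ a uniformizer. Define a free $R\otimes\cO_P$-lattice $M_P\subseteq\cM$ as follows.

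If $P$ is not above $\Sigma$, the integral closure $\cO_P'$ of $\cO_P$ in $K'\otimes_K\cK$ is \'etale over $\cO_P$. We put
\[
M_P:=w_P^{\,n\ord_P\Xi}\Hom_{G_K}(V,\cO_P').
\]
If $P$ is above $\Sigma$, we let $M_P$ be $w_P^c$ times the span of a fixed basis of $\cM$. Since $\phi$ multiplies orders by $q$, we can choose one $c$ so large that $\psi M_{P^{(1)}}\subseteq w_PM_P$ for all such $P$. (Compare the taming modules of \cite{FGHP}.)

Put $M'_\xi=w_\xi^{-n}M_\xi$, and $M_P'=M_P$ for $P\neq\xi$. By \'etale descent and the formula for $\dv a$,
\begin{equation}\label{generate}
\psi M_{P^{(1)}}\text{ generates }M_P'\text{ over }\cO_P\text{ whenever }P\text{ is not above }\Sigma.
\end{equation}
Let $M=\bigcap_PM_P$ and $M'=\bigcap_PM'_P$. Choose a nonconstant function $t\in A$, and put $\vartheta=t(\xi)$. Then $|\vartheta|>1$, the module $M$ is projective of constant rank over $R[t]$, and $M'/M=M'_\xi/M_\xi$ is free over $R$. So we are in the setting of \S\ref{setting}, with
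\[
M_\infty=\Hom_{G_K}(V,\cK_\infty^\sep).
\]

We compute $L(T)$. The module $M/\wp M$ is a direct sum of modules $M/\fp^cM$ with $\fp\mid\wp$. Locally at $\fp$, the operator $\psi$ sends $\fp^iM$ into $\fp^{i+1}M$ for $i\geq1$, and also for $i=0$ if $\fp\in\Sigma$. Hence only the quotients $M/\fp M$ with $\fp\notin\Sigma$ contribute. Such a quotient is the sum of the fibres at the points $P\mid\fp$, which $\psi$ permutes cyclically. Evaluation at a point above $P$ identifies the fibre with $V^*$, and $\psi^{\deg\fp}$ acts on it as the transpose of $\lambda(\fp)^{-n}\rho(\Frob_\fp)$. Therefore
\[
L(T)=\prod_{\fp\notin\Sigma}{\det}_R\bigl(1-T^{\deg\fp}[\fp]^{-n}\rho(\Frob_\fp)\bigr)^{-1}.
\]
This product converges uniformly on $|T|\leq1$. So $L(1)=\Theta$, and Theorem \ref{class} applies.

\subsubsection{The entries of the regulator}
Take any frame containing $K'(\eta)$. For $f\in U$ and $v\in V$ put $f_v:=\iota(f(v))\in\kb((z))$. Since $(1-\psi^\ell)f\in\cM$, we have
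\begin{equation}\label{mahler}
\s f_v\in a_\ell^n f_v+\cE.
\end{equation}
Write $f=\sum c_i(t)e_i$ in a fixed $\kb[t]$-basis $(e_i)$ of $M$. By Theorem \ref{class} the $f_v$ are admissible. For $j\gg0$, independently of $f$ and $v$,
\[
f_v(\alpha_j)=\sum c_i(\vartheta^{Q^j})\,e_i(v)(\xi_E^{(j)}).
\]
Let $\ev_j(f)\in V^*_\CC$ be the linear form $v\mapsto f_v(\alpha_j)$. Finally put
\[
H:=\{f\in M_\infty:\psi f=f\}\subseteq U.
\]

\begin{proposition}\label{formula}
\begin{enumerate}
\item[(a)] We have $U\cap\cM=M$ and $H\cap M=0$.
\item[(b)] There is an isomorphism of $R$-modules $H\cong\Hom_{D_K}(V,\eps^n)$, and $f_v\in\kb\,\omega_K^n$ for $f\in H$.
\item[(c)] There is an $R$-module $U_0$ with $H+M\subseteq U_0\subseteq U$ and $U_0/M$ free of rank $m$, having the following property. For $j\gg0$ there is an $R$-linear map $\per_j:U_0/M\to V^*_\CC$ such that
\[
\Theta\in R^\times\cdot\det(\per_j),\qquad\per_j(f)-\ev_j(f)\in V^*\quad(f\in U_0),
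\]
and $\per_j=\ev_j$ on $H$.
\end{enumerate}
\end{proposition}

\begin{proof}
(a) Let $f\in U\cap\cM$. If $f\notin M_\xi$, then \eqref{generate} and $f-\psi f\in M'$ show inductively that $f\notin M_{\xi^{(-i)}}$ for every $i\geq0$. This is impossible, since $f$ has finitely many poles. So $\reg(f)=0$, and $f\in M$ by Theorem \ref{class}. The second assertion follows from Corollary \ref{injective}.

(b) The operator $\psi$ permutes the $\delta$ components of $M_\infty$ cyclically. So $H$ is isomorphic to the space of fixed vectors of $\psi^\delta$ in the component at $\bar\xi$. Write $\FF'((z'))$ for the closure of the Galois extension $K'(\eta,\FF_\infty)^{\mathrm{gal}}$ of $K$ in $\CC_\infty$, where the superscript denotes Galois closure. By Frobenius reciprocity the component at $\bar\xi$ is $\Hom_{D_K}(V,\mathcal B)$, where
\[
\mathcal B=\FF'((z'))\otimes_{K_\infty}\kb((\varpi))=(\FF'\otimes_{\FF_\infty}\kb)((z')).
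\]
The map $\phi^\delta$ raises $z'$ and the elements of $\FF'$ to the power $q_\infty$, so its fixed ring in $\mathcal B$ is $\kb$. Since $\omega_K$ is a unit of $\mathcal B$, the fixed space of $\psi^\delta=a_\delta^{-n}\phi^\delta$ is $\kb\,\omega_K^n$. The group $D_K$ acts on it by $\eps^n$, and $\iota(f(v))$ depends only on the image of $f(v)$ in $\mathcal B$. This proves (b).

(c) Identify $\Pi$ with $M'_\xi/M_\xi$. If $q^N\geq n$, the map $\psi^N:M_{\xi^{(N)}}\to\Pi$ factors through the fibre of $M$ at $\xi^{(N)}$. By \eqref{generate}, this fibre maps isomorphically to the quotient $M'_\xi/w_\xi M'_\xi$ of $\Pi$. So its image $\Pi_0\subseteq\Pi$ is a free direct summand of rank $m$. These images decrease with $N$ and have the same dimension, so $\Pi_0$ is independent of $N$.

Take $N=\ell j$ with $j\gg0$. Then $\Xi$ avoids $\xi^{(N)}$, and evaluation at $\xi_E^{(j)}$ identifies the fibre with $V^*$. We obtain an isomorphism $B_j:V^*\to\Pi_0$. For $f=\sum c_i(t)e_i\in U$ and $g=(1-\psi)f$, we have near $t=\vartheta$
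\[
g+\psi f=\sum_{0\le i<N}\psi^ig+\sum_ic_i(t^{q^N})\,\psi^Ne_i.
\]
Since $c_i(t^{q^N})\equiv c_i(\vartheta^{q^N})$ modulo $(t-\vartheta)^{q^N}$, taking principal parts gives
\[
\reg(f)=A_j(f)+B_j(\ev_jf),
\]
where $A_j(f)\in\Pi$ is the principal part of $\sum_{i<N}\psi^ig$. Note that $A_j$ vanishes on $H$.

Thus $\reg$ induces a map $U/M\to\Pi/\Pi_0$ defined over $R$. It is surjective because $\det(\reg)$ is a unit. Let $U_0/M$ be its kernel, which is free of rank $m$ and independent of $j$. The map $\per_j=B_j^{-1}\circ\reg$ on $U_0/M$ has the required properties by Theorem \ref{class}.
\end{proof}

\begin{corollary}\label{even}
For $j\gg0$ we have $\omega_K(\alpha_j)\sim\tpi_K$, and Theorem \ref{main}(a) holds.
\end{corollary}

\begin{proof}
In case (I), Proposition \ref{formula}(b) shows that $\dim H=m$ if and only if $(\rho,n)$ is even. In that event $U_0=H\oplus M$, and so $L_K(\rho,n)\sim\omega_K(\alpha_j)^{nm}$.

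Take $\rho$ trivial and $n=q_\infty-1$. Then, as in \cite[Ch.~8]{Goss},
\[
\zeta_K(n)=-\sum_{I}[I]^n\sum_{0\neq b\in I}b^{-n}\in\kb\,\tpi_K^n,
\]
where $I$ runs over representatives of $\Pic A$. Indeed, each $\tpi_KI$ is the lattice of a Drinfeld module over $\kb$. Since $\zeta_K(n)\neq0$, we obtain $\omega_K(\alpha_j)\sim\tpi_K$.
\end{proof}

\subsection{Linear independence}\label{linear}
Keep $K$ and $n$ fixed. Let $V$ be any Artin representation, and let $f\in\Hom_{G_K}(V,\cK_\infty^\sep)$ satisfy $(1-\psi)f(V)\subseteq\cK^\sep$. Then
\[
N(f):=\{v\in V:(1-\psi)f(v)\in(1-\psi)\cK^\sep\}
\]
is a subrepresentation of $V$. As before, put $f_v=\iota(f(v))$ in a frame $E$ containing $K(\eta)$ and the field cut out by $V$.

\begin{lemma}\label{split}
\begin{enumerate}
\item[(a)] If $f_v\in\cE+\kb\,\omega_K^n$, then $v\in N(f)$.
\item[(b)] For $f\in U$ as in \S\ref{formulas}, we have $N(f)=V$ if and only if $f\in H+M$.
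\item[(c)] In case \textup{(II)}, let $f_0$ generate $U_0/M$, and let $V^+$ be the space of even functions. Then $N(f_0)=V^+$. Moreover $\langle\per_jf_0,v\rangle\in\kb\,\tpi_K^n$ for $v\in V^+$ and $j\gg0$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Put $u=(1-\psi)f(v)\in E\otimes_K\cK$. Modulo the image of $1-\psi$, each component of $u$ can be moved into the factor $\cE$ by a power of $\psi$. So $u$ is congruent to the $\cE$-component of $(1+\psi+\dots+\psi^{\ell-1})u$, which is $(1-a_\ell^{-n}\s)f_v$. If $f_v\in y+\kb\,\omega_K^n$ with $y\in\cE$, this equals $(1-\psi^\ell)y$, which is in the image of $1-\psi$.

(b) Suppose that $N(f)=V$. By Corollary \ref{injective}, for each $v$ there is a unique $y(v)\in\cK^\sep$ with $(1-\psi)y(v)=(1-\psi)f(v)$. By uniqueness $y$ is linear and equivariant. So $y\in U\cap\cM=M$, and $f-y\in H$. The converse is clear.

(c) Let $D_K$ act on $U_0/M\cong V^*$ through $G\subseteq R$. By Proposition \ref{formula}, $(H+M)/M$ is contained in the $\eps^n$-eigenspace and has the same dimension, so the two are equal. Write $v=xv_0$, where $x\in R$ and $v_0$ is the indicator function of $1\in G$. Then $v$ is even if and only if $xf_0\in H+M$. By (b), this holds if and only if $xV=Rv$ lies in $N(f_0)$, that is, $v\in N(f_0)$. In this case
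\[
\langle\per_jf_0,v\rangle=\langle\per_j(xf_0),v_0\rangle\in\kb\,\omega_K(\alpha_j)^n=\kb\,\tpi_K^n.\qedhere
\]
\end{proof}

Now take finitely many pairwise nonisomorphic irreducible representations $(\rho,V_\rho)$ of $G_K$, of dimensions $m_\rho$. For each one, put $h_\rho=\dim H$. Choose $f_{\rho,1},\dots,f_{\rho,m_\rho}\in U_0$ giving a basis of $U_0/M$, with the first $h_\rho$ forming a basis of $H$. Let $\mathbf x_{K,n}$ be the tuple of the series
\[
(f_{\rho,i})_v,\qquad h_\rho<i\leq m_\rho,\quad v\text{ in a basis of }V_\rho.
\]
If all $m_\rho\geq2$, we also allow one datum $(V,f_0)$ of type (II). We then add to $\mathbf x_{K,n}$ the series $(f_0)_v$, for $v$ in a basis of a complement of $V^+$.

\begin{proposition}\label{independent}
The entries of $\mathbf x_{K,n}$ are linearly independent over $\kb$ modulo $\cE+\kb\,\omega_K^n$.
\end{proposition}

\begin{proof}
If there is no datum of type (II), put $V=V^+=0$. Let $f$ be the sum of $f_0$ and the $f_{\rho,i}$ with $i>h_\rho$, defined on $V\oplus\bigoplus_\rho V_\rho^{m_\rho-h_\rho}$. We have $V^+\subseteq N(f)$, and by Lemma \ref{split}(a) it suffices to prove equality.

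Otherwise $N(f)/V^+$ contains a simple submodule. No two of the modules $V/V^+$ and $V_\rho^{m_\rho-h_\rho}$ have a common composition factor, so this submodule lies in one of them. By Lemma \ref{split}(c) it does not lie in $V/V^+$. By Schur's lemma it is therefore $\{(c_iv)_{i>h_\rho}:v\in V_\rho\}$, for some $\rho$ and some $c_i\in\kb$ not all zero. Then $N(\sum c_if_{\rho,i})=V_\rho$. By Lemma \ref{split}(b) we get $\sum_{i>h_\rho}c_if_{\rho,i}\in H+M$, contrary to the choice of basis.
\end{proof}

\subsection{Proof of Theorems \ref{main} and \ref{partial}}
Theorem \ref{main}(a) was proved in Corollary \ref{even}. Fix a finite set $S$ of base fields and finitely many pairs $(K,n)$ with $K\in S$ and $p\nmid n$. For each pair fix data as in \S\ref{linear}. Choose one frame containing all the fields involved, and take $j$ large.

Let $\Lambda$ be the group generated by the $\omega_K$, $K\in S$, modulo $\cE^\times$. By Lemma \ref{monomial} its rank is $\dim\Span\{\one_K:K\in S\}$. Proposition \ref{criterion}(a) and Corollaries \ref{values} and \ref{even} now give the transcendence degree in Theorem \ref{main}(b). If $\sum m_K\one_K=0$, then evaluating the relation of Lemma \ref{monomial} at $\alpha_j$ gives $\prod\tpi_K^{m_K}\in\kb$. These exponent vectors form a saturated lattice, so any further algebraic monomial would lower the transcendence degree. This proves (b).

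Next put $\mu_{K,n}=\omega_K^n$. If $\mu_{K,n}^{p^c}$ and $\mu_{K',n'}^{p^{c'}}$ have the same class in $\Lambda$, then $p^cn\one_K=p^{c'}n'\one_{K'}$ by Lemma \ref{monomial}. This forces $K=K'$, and then $n=n'$ and $c=c'$ because $p\nmid nn'$. By \eqref{omega}, \eqref{mahler} and Proposition \ref{independent}, the tuples $\mathbf x_{K,n}$ therefore satisfy the hypotheses of Proposition \ref{criterion}(b). Corollary \ref{values} now shows that
\begin{equation}\label{key}
\begin{gathered}
\text{the entries of all the }\mathbf x_{K,n}(\alpha_j)\text{ are algebraically independent}\\
\text{over }\mathcal P:=\kb(\tpi_K:K\in S).
\end{gathered}
\end{equation}

Let $(\rho,n)$ be odd, so that $h_\rho<m_\rho$. By Proposition \ref{formula}(c),
\[
L_K(\rho,n)\sim\det(\per_jf_{\rho,1},\dots,\per_jf_{\rho,m_\rho}).
\]
The first $h_\rho$ columns have entries in $\mathcal P$. The entries of the other columns are the numbers in \eqref{key} that belong to $(K,\rho,n)$, translated by elements of $\kb$. The determinant is a homogeneous polynomial over $\mathcal P$ of degree $m_\rho-h_\rho\geq1$ in these entries. It is a nonzero polynomial because $L_K(\rho,n)\neq0$. Distinct triples use disjoint sets of entries, and nonconstant polynomials in disjoint sets of variables are algebraically independent. Since $S$ and the finite set of triples were arbitrary, Theorem \ref{main}(c) follows.

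For a datum of type (II) and any $n$, Proposition \ref{formula}(c) gives $\Theta=x\per_jf_0$ with $x\in R^\times$. Hence
\[
Z_K(v,n)=\langle\per_jf_0,xv\rangle.
\]
Multiplication by $x$ is an automorphism of $V$ preserving $V^+$. For even $v$, Lemma \ref{split}(c) gives $Z_K(v,n)\in\kb\,\tpi_K^n$. Now let $p\nmid n$, and take a family of functions that is independent modulo $V^+$. Up to elements of $\mathcal P$, its values are independent $\kb$-linear forms in the numbers of \eqref{key} that belong to $f_0$. These numbers are disjoint from those used by the representations of dimension at least two and by the other pairs $(K,n)$. This proves Theorem \ref{partial}. \qed

\begin{proof}[Proof of Corollary \ref{zeta}]
The trivial representation of $G_{K_i}$ is even exactly when $(q_i-1)\mid n$. By Theorem \ref{main}(a) and the $p$-th power relations, the field is generated by the periods and the $\zeta_{K_i}(n)$ with $n\leq s$, $p\nmid n$ and $(q_i-1)\nmid n$. Apply parts (b) and (c), and count these $n$ by inclusion and exclusion.
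\end{proof}

For $K_r=\FF_{p^r}(\theta)$, choose $g_i\in G_k$ acting on $\overline{\FF}_p$ by $x\mapsto x^{p^i}$. Then $\one_{K_r}(g_i)=1$ exactly when $r\mid i$. This matrix is unitriangular, so the $\one_{K_r}$ are linearly independent, as claimed in the introduction.

We close with the zeta values of finite extensions.

\begin{corollary}
Let $K'/K$ be a finite separable extension of a base field, and let $G$ be the Galois group of its Galois closure. Put $\zeta_{K'/K}(n)=\sum_{\mathfrak a}[N_{K'/K}\mathfrak a]^{-n}$, summed over the nonzero ideals of the integral closure of $A$ in $K'$. Suppose that $(q_\infty-1)\mid n$ and that the image of $D_K$ lies in a normal $p$-subgroup of $G$. Then $\zeta_{K'/K}(n)\sim\tpi_K^{\,n[K':K]}$. In every other case $\zeta_{K'/K}(n)$ is transcendental over the field generated over $\kb$ by the periods of all base fields.
\end{corollary}

\begin{proof}
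Up to $\sim$, the value is the product of the $L_K(\rho,n)$ over the composition factors $\rho$ of the permutation representation of $G$. The $p$-th power relations preserve parity. So by Theorem \ref{main}, the first conclusion holds if all the factors are even, and the second holds otherwise. The trivial representation is a factor. Hence all factors are even exactly when $\eps^n=1$ and $D_K$ acts trivially on each of them. For a faithful representation in characteristic $p$, the elements acting trivially on all composition factors form the largest normal $p$-subgroup of $G$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{And} G. W. Anderson, \emph{An elementary approach to $L$-functions mod $p$}, J. Number Theory \textbf{80} (2000), 291--303.

\bibitem{ABP} G. W. Anderson, W. D. Brownawell and M. A. Papanikolas, \emph{Determination of the algebraic relations among special $\Gamma$-values in positive characteristic}, Ann. of Math. \textbf{160} (2004), 237--313.

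\bibitem{AT} G. W. Anderson and D. S. Thakur, \emph{Tensor powers of the Carlitz module and zeta values}, Ann. of Math. \textbf{132} (1990), 159--191.

\bibitem{ANT} B. Angl\`es, T. Ngo Dac and F. Tavares Ribeiro, \emph{A class formula for admissible Anderson modules}, Invent. Math. \textbf{229} (2022), 563--606.

\bibitem{BCPW} W. D. Brownawell, C.-Y. Chang, M. A. Papanikolas and F.-T. Wei, \emph{Function field analogue of Shimura's conjecture on period symbols}, preprint, 2022.

\bibitem{Carlitz} L. Carlitz, \emph{On certain functions connected with polynomials in a Galois field}, Duke Math. J. \textbf{1} (1935), 137--168.

\bibitem{CGL} X. Caruso, Q. Gazda and A. Lucas, \emph{Class formulas for effective Anderson motives}, arXiv:2609.17321.

\bibitem{CPY} C.-Y. Chang, M. A. Papanikolas and J. Yu, \emph{Frobenius difference equations and algebraic independence of zeta values in positive equal characteristic}, Algebra Number Theory \textbf{5} (2011), 111--129.

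\bibitem{CY} C.-Y. Chang and J. Yu, \emph{Determination of algebraic relations among special zeta values in positive characteristic}, Adv. Math. \textbf{216} (2007), 321--345.

\bibitem{Col} R. F. Coleman, \emph{$p$-adic Banach spaces and families of modular forms}, Invent. Math. \textbf{127} (1997), 417--479.

\bibitem{Dem} F. Demeslay, \emph{A class formula for $L$-series in positive characteristic}, arXiv:1412.3704.

\bibitem{Denis98} L. Denis, \emph{Ind\'ependance alg\'ebrique de diff\'erents $\pi$}, C. R. Acad. Sci. Paris \textbf{327} (1998), 711--714.

\bibitem{Denis06} L. Denis, \emph{Ind\'ependance alg\'ebrique de logarithmes en caract\'eristique $p$}, Bull. Austral. Math. Soc. \textbf{74} (2006), 461--470.

\bibitem{Dwork} B. Dwork, \emph{On the rationality of the zeta function of an algebraic variety}, Amer. J. Math. \textbf{82} (1960), 631--648.

\bibitem{Est} G. Estienne, \emph{Mahler's method and Carlitz logarithm}, arXiv:2603.18832.

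\bibitem{Fer} G. Fernandes, \emph{M\'ethode de Mahler en caract\'eristique non nulle: un analogue du th\'eor\`eme de Ku. Nishioka}, Ann. Inst. Fourier \textbf{68} (2018); arXiv:1707.08033.

\bibitem{FGHP} J. Ferrara, N. Green, Z. Higgins and C. D. Popescu, \emph{An equivariant Tamagawa number formula for Drinfeld modules and applications}, Algebra Number Theory \textbf{16} (2022).

\bibitem{GN} O. Gezmi\c{s} and C. Namoijam, \emph{On the transcendence of special values of Goss $L$-functions attached to Drinfeld modules}, arXiv:2110.02569.

\bibitem{Goss} D. Goss, \emph{Basic structures of function field arithmetic}, Springer, Berlin, 1996.

\bibitem{GND} N. Green and T. Ngo Dac, \emph{Algebraic relations among Goss's zeta values on elliptic curves}, arXiv:2004.08461.

\bibitem{Kub} K. K. Kubota, \emph{On the algebraic independence of holomorphic solutions of certain functional equations and their values}, Math. Ann. \textbf{227} (1977), 9--50.

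\bibitem{LP} B. A. Lutes and M. A. Papanikolas, \emph{Algebraic independence of values of Goss $L$-functions at $s=1$}, J. Number Theory \textbf{133} (2013), 1000--1011.

\bibitem{Mat} D. Matsuzuki, \emph{Multiple zeta values with varying constant fields}, arXiv:2407.00403.

\bibitem{Pap} M. A. Papanikolas, \emph{Tannakian duality for Anderson--Drinfeld motives and algebraic independence of Carlitz logarithms}, Invent. Math. \textbf{171} (2008), 123--174.

\bibitem{Pel} F. Pellarin, \emph{An introduction to Mahler's method for transcendence and algebraic independence}, arXiv:1005.1216.

\bibitem{Serre} J.-P. Serre, \emph{Endomorphismes compl\`etement continus des espaces de Banach $p$-adiques}, Publ. Math. IH\'ES \textbf{12} (1962), 69--85.

\bibitem{Tae} L. Taelman, \emph{Special $L$-values of Drinfeld modules}, Ann. of Math. \textbf{175} (2012), 369--391.

\bibitem{TW} Y. Taguchi and D. Wan, \emph{$L$-functions of $\varphi$-sheaves and Drinfeld modules}, J. Amer. Math. Soc. \textbf{9} (1996), 755--781.

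\bibitem{Tha} D. S. Thakur, \emph{Shtukas and Jacobi sums}, Invent. Math. \textbf{111} (1993), 557--570.

\bibitem{Ye} J. Ye, \emph{On the transcendence of twisted special $L$-values at non-negative integers in characteristic $p$}, arXiv:2607.26416.

\bibitem{Yu} J. Yu, \emph{Transcendence and special zeta values in characteristic $p$}, Ann. of Math. \textbf{134} (1991), 1--23.

\end{thebibliography}

\end{document}
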